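# Unambiguity of regular languages of infinite trees is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is decidable, and EXPTIME-complete, whether the language of a given parity automaton on infinite trees is accepted by some unambiguous automaton. The algorithm tests two conditions on a finite algebra recognising the language. The main tool is a selection theorem for such algebras. This theorem also proves the conjecture of Bilkowski and Skrzypczak that no choice function on thin trees is definable in monadic second-order logic (MSO).

## 1. Introduction

A principal aim of algebraic language theory is to decide membership in natural classes of languages. Blumensath [2, 3] developed algebras for infinite trees with this aim in view. His branch-continuous algebras compute the value of a tree from products along its branches. The recurring obstacle in applications is the lack of combinatorial principles leading from branches to whole trees [4]. We prove one such principle and apply it to unambiguity.

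An automaton is *unambiguous* if it has at most one successful run on each tree. It is *finitely ambiguous* if it has finitely many on each tree. A language has either property if some automaton for it does. A language is *bi-unambiguous* if both it and its complement are unambiguous.

### Previous results

- Gurevich and Shelah [8] proved that no choice function on the full binary tree is MSO-definable. Niwiński and Walukiewicz deduced that the language "some node carries $a$" is not unambiguous; see Carayol, Löding, Niwiński and Walukiewicz [6].
- Bilkowski and Skrzypczak [1] gave a sound test for bi-unambiguity and proved it complete for deterministic languages. Its completeness in general was conditional on their conjecture that choice is undefinable even on *thin* trees, those with countably many branches. They reformulated this conjecture as the existence of consistent markings (Section 2).
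- Skrzypczak [15] showed that unambiguous languages exhaust the alternating index hierarchy. Rabinovich and Tiferet [13] showed that the degrees of ambiguity form a strict hierarchy, and gave sufficient conditions for a language not to be finitely ambiguous.

Decidability of unambiguity is recorded as open in [1, 15]. To my knowledge, both this problem and the conjecture have remained open.

### New results

1. The conjecture of Bilkowski and Skrzypczak is true (Theorem A and Corollary 5).
2. Unambiguous languages have an algebraic characterisation (Theorem B).
3. Unambiguity of a language is EXPTIME-complete, and an unambiguous automaton can be built in exponential time whenever one exists (Theorem C).
4. Bi-unambiguity is decidable. Moreover, if a language and its complement are both finitely ambiguous, then both are unambiguous (Corollary 9).

## 2. Definitions and statements

A *tree* is a map $t:\{0,1\}^*\to\Sigma$, with $\Sigma$ finite. Its subtree at the node $u$ is $t|u$. An *automaton* $\mathcal A=(Q,I,\Delta,\Omega)$ is a nondeterministic parity tree automaton. A run is *accepting* if the lower limit of the priorities on every branch is even. It is *successful* if it is accepting and starts in $I$.

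We use Rabin's theorems [12]: the regular languages are exactly the MSO-definable ones, and every nonempty regular language contains a tree with finitely many distinct subtrees.

### Thin algebras

An *ω-semigroup* $(V,H)$ consists of a semigroup $V$, a left action of $V$ on a set $H$, and an infinite product $V^\omega\to H$. The infinite product is invariant under grouping consecutive factors, and $v_0(v_1v_2\cdots)=v_0v_1v_2\cdots$. We write $v^\omega=vvv\cdots$, and $V^1$ for $V$ with a new identity adjoined.

If $V$ and $H$ are finite, the sequences with a given product form an ω-regular language. This language is therefore MSO-definable and accepted by a deterministic parity word automaton [11].

A *thin algebra* [5, 1] is a finite nonempty ω-semigroup with elements $a(\Box,h),\,a(h,\Box)\in V$, for $a\in\Sigma$ and $h\in H$, such that
$$a(\Box,y)\,x=a(x,\Box)\,y=:a(x,y).$$
We call these elements *steps*. Shrinking $V$, we assume that the steps generate it.

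A *comb* $C$ is a nonempty finite or infinite path from the root, with a letter at each node. The path is its *spine*. Its *holes* are the children of spine nodes that are not on the spine. Let $J$ be the set of holes. Filling them with trees gives a tree $C((t_j)_j)$. Filling them with a tuple $y\in H^J$ gives a value $C(y)\in H$:

- A finite comb is evaluated bottom-up.
- An infinite comb evaluates to the product of its steps. The step at a spine node with letter $a$ is $a(\Box,y_j)$ if its right child $j$ is a hole, and $a(y_j,\Box)$ if its left child $j$ is a hole.

We write $y[j:=h]$ for $y$ with coordinate $j$ replaced by $h$. A comb *occurs at* a node $u$ of $t$ if its letters agree with $t|u$.

### Markings and envelopes

A marking $\tau:\{0,1\}^*\to H$ of $t$ is *consistent* [1] if
$$\tau(u)=C\big((\tau(uj))_{j\in J}\big)\quad\text{for every node $u$ and every comb $C$ occurring at $u$.}\tag{1}$$
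For one-node combs this is the *local equation* $\tau(u)=t(u)(\tau(u0),\tau(u1))$.

The local equations imply (1) for all finite combs. They also imply the following *tail principle*: if (1) holds along an infinite path from some node, then it holds from all earlier nodes of that path.

An *envelope* on $t$ assigns a nonempty set $S(u)\subseteq H$ to each node so that
$$C\Big(\prod_{j\in J}S(uj)\Big)\subseteq S(u)\quad\text{for every node $u$ and every comb $C$ occurring at $u$.}\tag{2}$$

**Theorem A.** *For every thin algebra, every tree $t$ and every envelope $S$ on $t$, there is a consistent marking $\tau$ of $t$ with $\tau(u)\in S(u)$ for all $u$. In particular, every tree has a consistent marking.*

### Recognisers

A *recogniser* of a language $L$ is a thin algebra with a surjection $\alpha$ from trees onto $H$ and a set $F\subseteq H$, such that $L=\alpha^{-1}(F)$ and
$$\alpha\big(C((t_j)_j)\big)=C\big((\alpha(t_j))_j\big)$$
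for all combs $C$ and trees $t_j$. We call $\alpha(t)$ the *type* of $t$. The *true marking* $u\mapsto\alpha(t|u)$ is consistent.

Every automaton $\mathcal A$ gives a recogniser of its language by the standard profile construction (compare [2]). Let $\alpha_{\mathcal A}(t)$ be the set of states from which $t$ has an accepting run. Let $H$ be the range of $\alpha_{\mathcal A}$, and let $F$ consist of the members of $H$ that meet $I$.

Let $\Pi$ be the set of priorities. The elements of $V$ are subsets of $Q\times\Pi\times Q$. They are multiplied by composing matching triples and taking the minimum priority. The steps are
$$a(\Box,Y)=\{(p,\Omega(p),q):(p,a,q,r)\in\Delta\text{ for some }r\in Y\}$$
and their mirror images. The action is $vX=\{p:(p,k,q)\in v\text{ for some }k\text{ and }q\in X\}$. Finally, $p_0\in v_0v_1\cdots$ if there are triples $(p_i,k_i,p_{i+1})\in v_i$ with $\liminf k_i$ even. Cutting and gluing runs at the holes of a comb shows that this is a recogniser.

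For any recogniser, define
$$x\rightsquigarrow y\iff\text{some tree of type $y$ has a consistent marking with value $x$ at the root.}$$
This relation is reflexive. We do not assume that it is transitive.

**Theorem B.** *Fix any recogniser of a regular language $L$. Then $L$ is unambiguous if and only if the following two conditions hold.*

**(U1)** *If $x\in F$ and $x\rightsquigarrow y$, then $y\in F$.*

**(U2)** *Let $C$ be a comb, and let $x,y\in H^J$ satisfy $x_j\rightsquigarrow y_j$ for all $j$. If $C(y[j:=x_j])\in F$ for every $j$, then $C(x)\in F$.*

**Examples.** Let $\Sigma=\{a,b,c\}$. Let the type of a tree be the set of letters from $\{a,b\}$ that occur in it, with all products given by union. Every constant marking of the all-$c$ tree is consistent, so $x\rightsquigarrow\emptyset$ for every $x$.

The language "some node carries $a$" therefore violates (U1). The language "no $a$ or no $b$" violates (U2): take the one-node comb $c$, with $y=(\emptyset,\emptyset)$ and $x=(\{a\},\{b\})$. This recovers examples from [6] and [1].

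**Theorem C.** *Deciding whether the language of a given nondeterministic parity tree automaton is unambiguous is EXPTIME-complete. If it is, an equivalent unambiguous automaton can be constructed in exponential time.*

## 3. Proof of Theorem A

We construct marked pieces whose root value is unaffected by changing any one leaf value. Stacking these pieces will give a consistent marking.

### 3.1 Reduction to a minimal finite system

Fix the algebra. The counterexamples $(t,S)$ form an MSO-definable set of labelled trees. By Rabin's theorem, it suffices to treat pairs $(t,S)$ with finitely many distinct subtrees.

Call these subtrees *sorts*. For a sort $g$, let $t_g$ be its $\Sigma$-labelling, and let $g\cdot u$ be its subtree at $u$. A *system* is a family of nonempty sets $S_g\subseteq H$ such that $C(\prod_jS_{g\cdot j})\subseteq S_g$ for every comb $C$ occurring at the root of $t_g$.

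The given envelope is a system. Replace it by an inclusion-minimal system $(S_g)$ contained in it.

Take a path in $t_g$ from the root to a node $u$. For each sibling $u'$ of a nonroot node of the path, choose a value in $S_{g\cdot u'}$. The product $v\in V^1$ of the resulting steps maps $S_{g\cdot u}$ into $S_g$. We call $v$, together with its source and target sorts, an *arrow*. It is *proper* if $u$ is not the root.

Arrows compose. If $w:S_g\to S_g$ is proper, then repeating its path shows that $w^\omega\in S_g$. Distinct arrows may induce the same function.

In this section a *relation* is a family of binary relations, one on each $S_g$. It is *invariant* if every arrow preserves it. A *congruence* is an invariant equivalence relation.

### 3.2 Blocks

A *block* of sort $g$ is a prefix-closed set $N\subseteq\{0,1\}^*$, possibly infinite, with values $\tau(u)\in S_{g\cdot u}$ for $u\in N$, such that:

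- every node of $N$ has either both children in $N$ (an *inner node*) or neither (a *leaf*);
- the root $\varepsilon$ is an inner node;
- equation (1) holds in $t_g$ for every comb whose spine consists of inner nodes.

Each leaf $\ell$ determines a proper arrow $c_\ell:S_{g\cdot\ell}\to S_g$, with side values taken from $\tau$. It satisfies $c_\ell\,\tau(\ell)=\tau(\varepsilon)$.

For an invariant relation $R$, an *$R$-block* is a block such that
$$\tau(\varepsilon)\mathrel R c_\ell\,y\qquad\text{for every leaf $\ell$ and every }y\in S_{g\cdot\ell}.$$
Call $R$ *attainable* if every sort has an $R$-block. The universal relation is attainable, using $N=\{\varepsilon,0,1\}$. Our goal is to show that equality is attainable.

**Lemma 1.** *If $R$ is attainable, every element of every $S_g$ is the root value of an $R$-block of sort $g$.*

*Proof.* Let $T_g\subseteq S_g$ be the nonempty set of such root values. By minimality, it suffices to show that $(T_g)$ is a system.

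Let $C$ occur at the root of $t_g$, and let $y_j\in T_{g\cdot j}$. Attach at each hole $j$ an $R$-block with root value $y_j$. Mark each spine node with the value of the part of $C$ starting there. By the tail principle, this is a block with root value $C(y)$.

Each of its leaf arrows has the form $vc$. Here $c$ is a leaf arrow of the block at some hole $j$, and $v$ is an arrow with $vy_j=C(y)$. For every argument $z$ we have $y_j\mathrel R cz$, so invariance gives $C(y)\mathrel R vcz$. Hence $C(y)\in T_g$. ∎

### 3.3 An order between consecutive congruences

The next lemma uses the method of minimal images from tame congruence theory [9]. The infinite product supplies a common fixed point, which forces an order to exist.

Let $\theta'\subsetneq\theta$ be congruences with no congruence strictly between them. Call a proper arrow *narrow* if its image lies in one $\theta$-class.

**Lemma 2.** *At least one of the following holds.*

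1. *Every narrow arrow maps $\theta$-related elements to $\theta'$-related elements.*
2. *There is an invariant preorder $\le$ such that ${\le}\cap{\ge}=\theta'$ and the equivalence generated by $\le$ is $\theta$.*

*Proof.* Suppose that alternative 1 fails. Among all narrow arrows violating it, choose $f:S_{g'}\to S_g$ whose image $M$ has least cardinality. Choose $x\mathrel\theta y$ with $(fx,fy)\notin\theta'$.

*Step 1: an arrow permuting $M$.* Consider the equivalence generated by $\theta'$ and all pairs $(vfx,vfy)$, where $v$ is an arrow with source $S_g$. It is a congruence, is contained in $\theta$, and strictly contains $\theta'$. So it equals $\theta$.

Thus $x$ and $y$ are joined by a chain of generating pairs. Applying $f$ to this chain, we find an arrow $v:S_g\to S_{g'}$ with $(fvfx,fvfy)\notin\theta'$. The narrow arrow $fvf$ violates alternative 1 and has its image inside $M$. By minimality its image is $M$.

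It follows that $fv$ belongs to the finite semigroup
$$W=\{w:S_g\to S_g\text{ a proper arrow}\;:\;w(S_g)=w(M)=M\}.$$

*Step 2: a common fixed point.* Choose an idempotent $e$ in the minimal ideal of $W$. Then $eWe$ is a finite group with identity $e$. Also, $e$ acts on $M$ as an idempotent permutation, hence as the identity.

Put $p=e^\omega\in S_g$. Since $ep=p$, we have $p\in M$. For $w\in W$, some positive power of $ewe$ is $e$, so $(ewe)^\omega=p$. Therefore
$$wp=ewe\,p=ewe\,(ewe)^\omega=p.\tag{3}$$

*Step 3: the order.* The set $M$ meets at least two $\theta'$-classes. Choose $q\in M$ with $(p,q)\notin\theta'$. Since $f$ is narrow, $p\mathrel\theta q$.

Let $\le$ be the preorder generated by $\theta'$ and all pairs $(vp,vq)$, where $v$ is an arrow with source $S_g$. It is invariant, is contained in $\theta$, and satisfies $p\le q$.

Suppose that $q\le p$, witnessed by a chain $q=z_0,\dots,z_n=p$ of generating pairs. Since $ez_0=q$ and $ez_n=p$, there is an $i$ such that $ez_{i+1}$ is $\theta'$-related to $p$ and $ez_i$ is not. Then $(z_i,z_{i+1})\notin\theta'$, so $(z_i,z_{i+1})=(vp,vq)$ for an arrow $v:S_g\to S_g$.

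Put $w=eve$. Its image lies in $M$, and $(wp,wq)=(ez_i,ez_{i+1})\notin\theta'$. By minimality its image is $M$. Since $w=we$, also $w(M)=M$. Hence $w\in W$, and (3) gives $ez_i=wp=p$, a contradiction.

Thus $q\not\le p$. The congruence ${\le}\cap{\ge}$ contains $\theta'$ and is strictly contained in $\theta$, so it equals $\theta'$. The equivalence generated by $\le$ is a congruence that lies in $\theta$ and strictly contains $\theta'$, so it equals $\theta$. ∎

**Lemma 3.** *Equality is attainable.*

*Proof.* There are finitely many congruences, and the universal one is attainable. So it suffices to show, for $\theta'\subsetneq\theta$ as above, that if $\theta$ is attainable then so is $\theta'$.

Suppose alternative 1 holds. Take a $\theta$-block. Its leaf arrows are narrow. By Lemma 1, attach at each leaf $\ell$ a $\theta$-block with root value $\tau(\ell)$. The result is a block whose leaf arrows have the form $c_\ell c$, where $\tau(\ell)\mathrel\theta cy$ for all $y$. Alternative 1 gives $\tau(\varepsilon)\mathrel{\theta'}c_\ell cy$. So the result is a $\theta'$-block.

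Suppose alternative 2 holds. Let $P_k$ be $\le$ for even $k$ and $\ge$ for odd $k$. Define invariant relations
$$R_0=\theta',\qquad R_{k+1}=\{(x,z):x\mathrel{P_k}y\text{ and }y\mathrel{R_k}z\text{ for some }y\}.$$
For large $k$ we have $R_k=\theta$. Also, $x\mathrel{\theta'}y$ and $y\mathrel{R_k}z$ imply $x\mathrel{R_k}z$.

Assume that $R_{k+1}$ is attainable. In a given $S_g$, choose a $P_k$-maximal element $m$, so that $m\mathrel{P_k}y$ implies $m\mathrel{\theta'}y$. Then $m\mathrel{R_{k+1}}z$ implies $m\mathrel{R_k}z$. By Lemma 1 there is an $R_{k+1}$-block with root value $m$, and this is an $R_k$-block.

Hence $R_k$ is attainable. By downward induction, so is $R_0=\theta'$. ∎

### 3.4 Stacking blocks

Start with an equality-block at the root of $t$. Using Lemmas 1 and 3, attach at every leaf an equality-block with the matching sort and root value, and repeat forever. Roots of blocks are inner nodes, so every node eventually receives a value. The resulting marking $\tau$ lies inside $S$ and satisfies the local equations.

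Consider a branch. If it eventually stays in one block, then (1) holds along it from all sufficiently late nodes.

Otherwise it crosses infinitely many blocks from root to leaf. Consider one crossing, from $u$ to $u'$, with leaf arrow $c$. Evaluate the comb that follows the branch from $u'$, using $\tau$ at the holes. Since $(S_g)$ is a system, the result $y$ lies in the source set of $c$. The comb from $u$ has value $cy$, which equals $\tau(u)$ because the block is an equality-block.

In both cases the tail principle gives (1) at every node of the branch. This proves Theorem A. ∎

## 4. Thin choice, and necessity in Theorem B

The first lemma develops the connection between markings and runs introduced in [1].

**Lemma 4.** *Let $\mathcal B$ be an automaton. Let $\sigma$ be a consistent marking of $t$ in the recogniser of $\mathcal B$, such that $\sigma(\varepsilon)$ contains an initial state.*

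1. *There is a run $\rho$ on $t$, starting in an initial state, with $\rho(u)\in\sigma(u)$ for all $u$.*
2. *Fix such a run and a branch $\beta$. Form $t'$ by filling each hole $j$ of the comb along $\beta$ with any tree of $\alpha_{\mathcal B}$-type $\sigma(j)$. For every $n$, some successful run on $t'$ agrees with $\rho$ on the first $n$ nodes of $\beta$.*
3. *If $\mathcal B$ is finitely ambiguous, then $\rho$ is successful.*

*Proof.* For part 1, choose transitions top-down using the local equations.

For part 2, consistency shows that the true marking of $t'$ agrees with $\sigma$ on $\beta$. Keep $\rho$ on the first $n$ nodes of $\beta$ and their children. At each hole of this finite comb, the subtree of $t'$ has an accepting run from the assigned state. Attach these runs.

For part 3, the tree $t'$ has finitely many successful runs. By part 2, one of them agrees with $\rho$ on all of $\beta$. So $\rho$ satisfies the parity condition on $\beta$, and $\beta$ was arbitrary. ∎

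Call $X\subseteq\{0,1\}^*$ *thin* if its prefix closure contains at most countably many infinite branches.

**Corollary 5 (the conjecture of [1]).** *No MSO formula $\varphi(x,X)$ selects exactly one element $x\in X$ from every nonempty thin set $X$.*

*Proof.* Suppose that $\varphi$ does. Identify sets with their characteristic trees. Build an automaton $\mathcal B$ that guesses $x$, together with a run verifying $\varphi(x,X)$.

The automaton guesses $x$ by flagging the path to it. The root is flagged. A flagged node either passes the flag to exactly one child, or belongs to $X$ and is declared to be $x$. Flagged states have odd priority, so the flagged path of a successful run is finite.

Let $Z=\{\alpha_{\mathcal B}(X):X\text{ nonempty and thin}\}$. Take a comb occurring in the tree of the empty set, and fill its holes with nonempty thin sets. The result is again nonempty and thin. So the constant assignment $Z$ is an envelope on the tree of the empty set.

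Theorem A gives a consistent marking $\sigma$ with values in $Z$. Its root value contains an initial state. Let $\rho$ be a run as in Lemma 4(1). No node can be declared to be $x$, so the flagged nodes of $\rho$ form an infinite branch $\beta$.

Apply Lemma 4(2), filling the holes with nonempty thin sets. We obtain one nonempty thin set that has successful runs with arbitrarily long flagged paths. So $\varphi$ selects infinitely many of its elements, a contradiction. ∎

For the proof of Theorem B, fix a recogniser $(V,H,\alpha,F)$ of $L$. Theorem A transfers its markings to the recogniser of any automaton.

**Lemma 6.** *Let $x\rightsquigarrow y$, and let $\mathcal B$ be any automaton. There are trees $s,t$ with $\alpha(s)=x$ and $\alpha(t)=y$, such that $t$ has a consistent marking in the recogniser of $\mathcal B$ with root value $\alpha_{\mathcal B}(s)$.*

*Proof.* Let the tree $t$ and the marking $\tau$ witness $x\rightsquigarrow y$. Put
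$$S(u)=\{\alpha_{\mathcal B}(s):\alpha(s)=\tau(u)\}.$$
These sets are nonempty because $\alpha$ is surjective. If $C$ occurs at $u$ and $\alpha(s_j)=\tau(uj)$ for all $j$, then $C((s_j)_j)$ has $\alpha$-type $\tau(u)$. Hence $S$ is an envelope in the recogniser of $\mathcal B$. Apply Theorem A. ∎

**Necessity of (U1).** Assume only that $L$ is accepted by a finitely ambiguous automaton $\mathcal B$. Let $x\in F$ and $x\rightsquigarrow y$, and take $s,t$ from Lemma 6. Since $s\in L$, the set $\alpha_{\mathcal B}(s)$ contains an initial state. By Lemma 4(3), $t\in L$. Thus $y\in F$.

**Necessity of (U2).** Now let $\mathcal B$ be unambiguous, and let $C,x,y$ satisfy the hypotheses of (U2). For each hole $j$, apply Lemma 6 to $x_j\rightsquigarrow y_j$. This gives trees $s_j,t_j$ and a marking $\sigma_j$ of $t_j$. Put $t=C((t_j)_j)$.

Fix $j$. Let $t^j$ be $t$ with the subtree at $j$ replaced by $s_j$. By hypothesis, $t^j\in L$. Mark $t$ by $\sigma_j$ in the subtree at $j$, and by the true $\alpha_{\mathcal B}$-marking of $t^j$ elsewhere.

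The two markings agree at $j$, so the local equations hold. Every branch eventually enters either the subtree at $j$ or a subtree disjoint from it, where $t$ and $t^j$ coincide. By the tail principle, the marking is consistent. Its root value contains an initial state.

By Lemma 4, $t$ has a successful run whose state at $j$ lies in $\alpha_{\mathcal B}(s_j)$. By unambiguity, this is the same run for every $j$. Keep it on the spine and holes of $C$, and attach accepting runs on all the $s_j$. This shows that $C((s_j)_j)\in L$, that is, $C(x)\in F$. ∎

## 5. Sufficiency in Theorem B

In every recogniser,
$$x_j\rightsquigarrow y_j\text{ for all }j\quad\Longrightarrow\quad C(x)\rightsquigarrow C(y).\tag{4}$$
To see this, put the witnessing marked trees in the holes, and mark the spine by evaluating at $x$.

Now assume (U1) and (U2). Call $x,y\in H$ *adjacent* if $x\rightsquigarrow y$ or $y\rightsquigarrow x$. Connectedness and components of a subset of $H$ refer to the graph induced on that subset. Two elements of $H\times H$ are adjacent if they agree in one coordinate and are adjacent in the other.

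Call $X\subseteq H$ *closed* if $x\in X$ and $x\rightsquigarrow y$ imply $y\in X$. By (U1) and (4), the set $v^{-1}F=\{h:vh\in F\}$ is closed for every $v\in V^1$. So are its components. Let $\mathcal K$ be the family of all these components. They will serve as states of the unambiguous automaton.

We also need the following consequence of (4):
$$\text{if every $K_j$ is connected, then }C\Big(\prod_jK_j\Big)\text{ is connected.}\tag{5}$$
Indeed, any two tuples of the product are joined within it by at most $|H|$ moves $z\to z'$ in which $z_j$ and $z'_j$ are adjacent for all $j$. For such a move, choose $m_j\in\{z_j,z'_j\}$ with $z_j\rightsquigarrow m_j$ and $z'_j\rightsquigarrow m_j$. Then $C(z)$ and $C(z')$ are both adjacent to $C(m)$.

### 5.1 Components are products

**Lemma 7.** *Let $C$ be a comb and $P=\{y\in H^J:C(y)\in F\}$. For $y\in P$, let $K_j(y)$ be the component of $y_j$ in $\{h:y[j:=h]\in P\}$. If $z_j\in K_j(y)$ for all $j$, then $z\in P$ and $K_j(z)=K_j(y)$ for all $j$.*

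*Proof.* Call $z$ a *neighbour* of $y\in P$ if, for every $j$, the value $z_j$ is adjacent to $y_j$ and $y[j:=z_j]\in P$.

*Every neighbour lies in $P$.* Put $x_j=z_j$ if $z_j\rightsquigarrow y_j$, and $x_j=y_j$ otherwise. By (U2), $x\in P$. Since $x_j\rightsquigarrow z_j$ for all $j$, (4) and (U1) give $z\in P$.

*Neighbours have the same sets $K_i$.* Let $z$ be a neighbour of $y$. Fix $i$ and a walk $y_i=w_0,\dots,w_n$ in $K_i(y)$. We claim that
$$y[i:=w_k][j:=z_j]\in P\qquad\text{for all $k$ and all }j\ne i.$$
For $k=0$ this holds by assumption. If it holds for $k$, then $y[i:=w_{k+1}][j:=z_j]$ is a neighbour of $y[i:=w_k]$. This proves it for $k+1$.

By the claim, $z[i:=w_k]$ is a neighbour of $y[i:=w_k]$, so it lies in $P$. Thus $K_i(y)$ is a connected subset of $\{h:z[i:=h]\in P\}$ containing $z_i$. Hence $K_i(y)\subseteq K_i(z)$ for every $i$. In particular $y$ is a neighbour of $z$, and the reverse inclusions follow.

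Finally, every tuple of $\prod_jK_j(y)$ is reached from $y$ by at most $|H|$ coordinatewise adjacent moves within this product. By induction, each move goes to a neighbour and preserves all the sets $K_j$. ∎

### 5.2 The canonical run

A *frame* on $t$ is a labelling $S:\{0,1\}^*\to\mathcal K$ such that:

- $S(\varepsilon)$ is a component of $F$;
- for every $u$, the set $S(u0)\times S(u1)$ is a component of $\{(x,y):t(u)(x,y)\in S(u)\}$.

Distinct components are disjoint. Induction from the root therefore gives the following property.

**Rigidity.** *Suppose two trees have the same comb along a branch, and each carries a frame. If the frames intersect at every spine node and every hole of this comb, then they are equal at all these nodes.*

Let $t\in L$. For a node $u$, let $c_u\in V^1$ be the product of the steps from the root to $u$, with the true types as side values. Define $S_t(u)$ to be the component of $\alpha(t|u)$ in $c_u^{-1}F$.

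**Lemma 8.** *$S_t$ is both an envelope and a frame.*

*Proof.* Let $C$ be a comb occurring at the root, and let $y$ list the true types at its holes. Then $C(y[j:=h])=c_jh$, so
$$K_j(y)=S_t(j).\tag{6}$$

Let $D$ be a comb occurring at $u$. Extend it upwards to a comb $C$ occurring at the root. By (6) and Lemma 7, the set $D(\prod_jS_t(uj))$ lies in $c_u^{-1}F$. It contains $\alpha(t|u)$ and is connected by (5). Hence it lies in $S_t(u)$. So $S_t$ is an envelope.

In particular, the connected set $S_t(u0)\times S_t(u1)$ lies in $\{(x,y):t(u)(x,y)\in S_t(u)\}$. We show that it is a whole component.

Take $(z_0,z_1)\in S_t(u0)\times S_t(u1)$. Let $h$ be adjacent to $z_0$, with $t(u)(h,z_1)\in S_t(u)$. Consider the comb whose spine runs from the root to $u$. Let $z$ assign $z_0,z_1$ to the holes $u0,u1$, and the true types to all other holes. Then $h\in K_{u0}(z)$, and $K_{u0}(z)=S_t(u0)$ by (6) and Lemma 7. The other coordinate is symmetric. ∎

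### 5.3 The automaton

Choose a representative $h_K\in K$ for each $K\in\mathcal K$. The automaton $\mathcal U$ guesses a frame $S$. On every branch $u_0,u_1,\dots$ it checks
$$v_iv_{i+1}\cdots\in S(u_i)\quad\text{for all }i.\tag{7}$$
Here $v_i$ is the step from $u_i$ to $u_{i+1}$ whose side value is the representative of the set at the sibling of $u_{i+1}$.

Condition (7) is ω-regular, so $\mathcal U$ can check it by running a deterministic parity word automaton along all branches. The successful runs of $\mathcal U$ then correspond bijectively to the frames satisfying (7).

If $t\in L$, then $S_t$ is such a frame by Lemma 8.

Conversely, let $S$ be such a frame on an arbitrary tree $t$. We first show that it is an envelope. Fix a branch $\beta$. Form $t'$ by filling each hole $j$ of the comb along $\beta$ with a tree of type $h_{S(j)}$. By (7), we have $\alpha(t'|u)\in S(u)$ at all spine nodes and holes of this comb. In particular, $t'\in L$.

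By rigidity, $S$ and $S_{t'}$ agree at these nodes. Since $S_{t'}$ is an envelope, $S$ satisfies (2) for all combs along $\beta$. As $\beta$ was arbitrary, $S$ is an envelope on $t$.

Theorem A now gives a consistent marking $\tau$ of $t$ inside $S$. For every $u$ we have $\tau(u)\rightsquigarrow\alpha(t|u)$. Since $S(u)$ is closed, it contains $\alpha(t|u)$. Hence $t\in L$, and rigidity gives $S=S_t$.

Thus $\mathcal U$ accepts $L$ and is unambiguous. This completes the proof of Theorem B. ∎

**Corollary 9.** *For a regular language $L$ with any recogniser, the following are equivalent.*

1. *$L$ is bi-unambiguous.*
2. *$L$ and its complement are finitely ambiguous.*
3. *Whenever $x\rightsquigarrow y$, we have $x\in F$ if and only if $y\in F$.*

*Proof.* Clearly 1 implies 2. The necessity of (U1) used only finite ambiguity, so 2 implies 3.

Assume 3. Then (U1) holds. In the situation of (U2), both $C(y[j:=x_j])$ and $C(x)$ are related to $C(y)$ by (4). So $C(y)\in F$, and then $C(x)\in F$. By Theorem B, $L$ is unambiguous. The same argument applies to the complement. ∎

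## 6. Decidability and complexity

Decidability is now immediate. In the recogniser of an automaton, the set $H$, the relation $\rightsquigarrow$, and conditions (U1) and (U2) are effectively expressible in MSO. Rabin's decidability theorem applies. It also decides condition 3 of Corollary 9.

For the exponential bound we need a small deterministic automaton that verifies infinite products. For idempotents, write $e>f$ if $ef=fe=f\ne e$. Let $\lambda$ be the greatest number of elements in a chain of idempotents of $V$.

We use Green's relations. Recall that $s\ge_{\mathcal J}s'$ means $s'\in V^1sV^1$. Finite semigroups are *stable*: $\mathcal J$-equivalent elements that are $\mathcal R$-comparable are $\mathcal R$-equivalent, and likewise for $\mathcal L$ [11].

**Lemma 10.** *Let $\mathcal M$ be a nonempty family of subsets of $H$. Consider sequences $(v_i,K_i)_i$ over $V\times\mathcal M$ such that $v_iK_{i+1}\subseteq K_i$ for all $i$. On these sequences, the condition "$v_iv_{i+1}\cdots\in K_i$ for all $i$" can be tested by a deterministic parity automaton with $((|V|+1)|\mathcal M|)^{O(\lambda)}$ states and $O(\lambda)$ priorities.*

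*Proof.* Let $d(s)$ be the largest $k$ for which there are idempotents $e_1>\dots>e_k$ with $e_k\ge_{\mathcal J}s$, or $0$ if there are none. Then $s\ge_{\mathcal J}s'$ implies $d(s)\le d(s')$. Moreover,
$$\text{if $e$ is idempotent, }s\ge_{\mathcal J}e\text{ and }d(s)=d(e),\text{ then }s\mathrel{\mathcal J}e.\tag{8}$$
To prove (8), take a longest chain for $s$ and write $e=xe_ky$. The element $e'=e_kyexe_k$ is idempotent, is $\mathcal J$-equivalent to $e$, and satisfies $e'\le e_k$. Since $d(e)=k$, we must have $e'=e_k$. This gives (8).

For each level $r\in\{1,\dots,\lambda\}$, the automaton greedily cuts the input into shortest nonempty segments whose product $s$ has $d(s)\ge r$. At each level it stores the product of the current segment and the set $K_i$ at its first position.

Call a completed segment, with product $s$ and first position $i$, *good* if $f^\omega\in K_i$ for some idempotent $f\mathrel{\mathcal R}s$. The automaton accepts if the highest level that completes infinitely many segments completes infinitely many good ones. This is a parity condition with $O(\lambda)$ priorities.

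We verify correctness. By Ramsey's theorem, some suffix of the input splits into factors that all have the same idempotent product $e$. Every finite factor of this suffix has product $\ge_{\mathcal J}e$. So the highest level completing infinitely many segments is $d(e)$.

Consider a segment at that level lying in this suffix, with first position $i$ and product $s$. By (8), $s\mathrel{\mathcal J}e$. Extend the segment to a sufficiently distant Ramsey cut, obtaining a product $s'$ with $s'e=s'$. Then $s'\mathrel{\mathcal J}e$, and stability gives $s'\mathrel{\mathcal R}s$ and $s'\mathrel{\mathcal L}e$.

Choose $x\in V^1$ with $xs'=e$. Then $f=s'x$ is idempotent and $fs'=s'$, so $f\mathrel{\mathcal R}s$. Furthermore,
$$f^\omega=s'(xs')^\omega=s'e^\omega=v_iv_{i+1}\cdots.$$
Any idempotent $f'\mathrel{\mathcal R}f$ has the same ω-power, because $f'^\omega=(ff')^\omega=f(f'f)^\omega=f^\omega$.

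So the segment is good exactly when the required membership holds at $i$. Membership at $i+1$ implies membership at $i$. It therefore holds everywhere if and only if infinitely many of these segments are good. ∎

### Proof of Theorem C

"Exponential" means $2^{\mathrm{poly}(n)}$, where $n$ is the size of the input automaton $\mathcal A$. We use the recogniser of $\mathcal A$, which has exponential size, and the following published facts.

- An alternating parity tree automaton can be converted in exponential time to a nondeterministic one with polynomially many priorities [7].
- Emptiness is decidable in exponential time for nondeterministic automata of exponential size whose acceptance condition is a conjunction of two parity conditions with polynomially many priorities. Convert to one parity condition with an appearance record, and solve the parity game [7].
- Chains of idempotent binary relations on an $m$-element set have at most $(m^2+m+2)/2$ elements (Jecker [10]).

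The map
$$v\mapsto\{((p,k),(q,\min(k,i))):(p,i,q)\in v,\ k\in\Pi\}$$
embeds $V$ in the semigroup of binary relations on $Q\times\Pi$. Hence $\lambda$ is polynomial in $n$. The ω-powers are computed by graph search. So, for families $\mathcal M$ of exponential size, the automata of Lemma 10 can be built in exponential time.

*Computing $H$ and $\rightsquigarrow$.* For $y\subseteq Q$, the language $\alpha_{\mathcal A}^{-1}(y)$ has an alternating automaton of polynomial size. Testing these languages for emptiness gives $H$, and then $V$.

To test $x\rightsquigarrow y$, intersect this language with that of a second automaton. The second automaton guesses a marking with root value $x$, checks the local equations, and verifies all branches by Lemma 10 with singleton sets. Testing the intersection for emptiness takes exponential time. Doing this for all pairs also decides (U1).

*Testing (U2).* Encode an infinite comb and tuples $x,y$ as a word. A word automaton guesses the values of all spine nodes under $x$ and under $y$. It verifies them by the local equations and two copies of the automaton of Lemma 10. It also stores the product of the steps read so far under $y$.

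This product, the current letter and direction, the value $x_j$, and the $y$-value of the next spine node determine $C(y[j:=x_j])$ at the current hole $j$. So the automaton can check every hypothesis of (U2), together with $C(x)\notin F$. It has exponential size, and it is nonempty exactly when an infinite comb violates (U2).

Finite combs are handled in the same way by an automaton on finite words, for which the local equations suffice.

*Construction.* We have $|\mathcal K|\le(|V|+1)|H|$. Using Lemma 10 to check (7), we construct $\mathcal U$ in exponential time. (If $L$ is empty, take an automaton with no initial state.)

*Hardness.* Universality of nondeterministic automata on finite trees is EXPTIME-hard [14]. The same holds for parity automata: pad finite trees with a new letter, and also accept all trees that are not such encodings.

Given $L$ over an alphabet with at least two letters, fix a letter $a$, and let $E$ be the set of trees containing $a$. As in Section 2, $E$ is not unambiguous. In polynomial time, construct an automaton for
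$$L'=\{t:\ t|0\in L\text{ or }t|1\in E\}.$$
If $L$ is universal, then $L'$ is universal and hence unambiguous.

Otherwise fix $s\notin L$, and suppose that $L'$ has an unambiguous automaton. Take as new initial states those occurring at node $1$ in successful runs on trees $a(s,t)$. The resulting automaton accepts $E$. It is unambiguous, because distinct successful runs on $t$ would extend to distinct successful runs on $a(s,t)$. This is a contradiction.

So $L'$ is unambiguous if and only if $L$ is universal. ∎
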